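# Spectral networks for holomorphic families of stability conditions on a disk

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haiden, Katzarkov and Simpson conjectured that a holomorphic family of stability conditions over a surface induces a stability condition on the Fukaya category with coefficients, whose semistable objects are those represented by finite spectral networks. Their main theorem treats one constant family, with six marked points forming a regular hexagon. We prove the conjecture over the Novikov field for all holomorphic families on a disk with convex boundary, provided the phases in each fiber are not dense. The marked points on the boundary and the area form are arbitrary, and the fibers may cross any walls. The main step shows that, on any compact surface, the validity of the conjecture is invariant under deformation of such families.

## 1. Introduction

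Special Lagrangian submanifolds are expected to be the semistable objects of a Bridgeland stability condition on the Fukaya category [B1, J]. If the ambient manifold is fibered over a surface with small fibers, they should collapse to graphs, the finite webs of Gaiotto–Moore–Neitzke [GMN].

Following a proposal of Kontsevich, Haiden, Katzarkov and Simpson [HKS] made this precise. To a surface $S$ with area form $\omega$, marked points $M$, and a triangulated DG-category $\mathcal E$, they attach a category $\mathcal F(S,M;\mathcal E)$ over the Novikov ring $\mathbf R$. Its objects are finite graphs with edges labelled by objects of $\mathcal E$, together with a Maurer–Cartan element. Given a holomorphic family $\sigma_z=(Z_z,\mathcal P_z)$ of stability conditions on $\mathcal E$, such an object is a *spectral network* of phase $\phi$ if at every point of every edge the label is semistable, and its phase and the grading of the edge add up to $\phi$. Let $\mathbf K$ be the Novikov field.

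**Conjecture 1.1** ([HKS, Conjecture 4.8]). *Under a suitable convexity assumption, $\mathcal F(S,M;\mathcal E)_{\mathbf K}$ has a stability condition with central charge $\sum_e\int_eZ_z(E_e)$, whose semistable objects of phase $\phi$ are the objects isomorphic to a spectral network of phase $\phi$.*

The case $\mathcal E=\mathrm{Perf}(\mathbf k)$ comes from [HKK]. The main theorem of [HKS] is the case of a regular hexagon and a constant symmetric stability condition on $D^b(A_2)$. Its proof uses the classification of objects in a tame category.

Since then, Aravena–Liu–Tevelev [ATL] have constructed stability conditions on $\mathcal E\otimes D^b(A_n)$ algebraically, and Kidwai–Tahar [KT] have determined the finite webs of particular cubic differentials. Haiden–Katzarkov–Kontsevich–Pandit [HKKP] pose the existence of network representatives as a problem, and conjecture a local model for the deformation of a vertex.

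We prove the conjecture for non-constant families on a disk, under two assumptions.

* **(G)** For each $z\in S$, the phases of $\sigma_z$-semistable objects are not dense in $\mathbb R$.
* **(C)** The boundary is uniformly convex for the flat metrics $|Z_z(E)|$. That is, $\kappa+\partial_n\log|Z_z(E)|\ge c>0$ for all $z\in\partial S$ and all $\sigma_z$-semistable $E\neq0$. Here $\kappa$ is the curvature of $\partial S$ and $n$ is the outward normal.

Throughout, the residue field $\mathbf k$ is algebraically closed of characteristic zero, and each Ext group of $\mathcal E$ is finite-dimensional.

**Theorem 1.2.** *Let $S$ be a closed disk with smooth boundary and any area form, and let $M\subset\partial S$ be finite and non-empty. Conjecture 1.1 holds for every holomorphic family satisfying (G) and (C).*

Condition (G) is automatic for the derived category of a Dynkin quiver. It also holds for the 2-Calabi–Yau families attached to spectral curves away from branch points [HKS, Example 4.9]. For a constant family, (C) is ordinary strict convexity. Thus the theorem contains [HKS, Theorem 6.1], and extends it to every $D^b(A_m\otimes A_n)$, including the wild cases.

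Some convexity is necessary. For a constant family, a disk with two marked points not joined by a segment has no non-zero spectral networks.

Theorem 1.2 will be deduced from the following statement, where $S$ is any compact surface as in Subsection 3.1.

**Theorem 1.3.** *Let $\sigma^s$, $s\in[0,1]$, be a piecewise smooth path of holomorphic families satisfying (G) and (C). If Conjecture 1.1 holds for $\sigma^0$, then it holds for $\sigma^1$.*

The difficulty is that vertices and edges of a network can break up into more complicated graphs when the family moves. We describe the nearby objects by paths of lattices and maximize a concave functional on them. The use of non-archimedean norms is in the spirit of [HKKP]. Our finiteness lemma is an analogue of the Allard–Almgren theorem on geodesic networks [AA]. The choice of representative in Section 6 adapts Langton's semistable reduction [L], and the induction on mass there is modelled on split attractor flows [D].

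Section 2 contains the algebraic tools. Section 3 shows that limits of spectral networks are finite graphs. Section 4 translates objects near such a graph into linear algebra. Section 5 constructs deformed networks, and Section 6 proves the two theorems.

## 2. Algebraic preliminaries

We first discuss lattices, then linear models for objects, and finally the correction of approximate isomorphisms. The field $\mathbf K$ is algebraically closed with value group $\mathbb R$. A bar denotes reduction to $\mathbf k$.

### 2.1 Lattices

A *lattice* in a finite-dimensional $\mathbf K$-vector space is the $\mathbf R$-span of a basis. Any two can be written as $h=\bigoplus\mathbf Rv_i$ and $h'=\bigoplus t^{\lambda_i}\mathbf Rv_i$, with *exponents* $\lambda_1\le\lambda_2\le\cdots$. The *volume* $\ell$ is defined up to a constant by $\ell(h)-\ell(h')=\sum\lambda_i$.

The basis vectors with $\lambda_i\le b$ span a subspace $\mathrm{Fil}_b\subset\bar h$, the image of $h\cap t^{-b}h'$. Those with $\lambda_i\geq b$ give a filtration of $\bar h'$ with the same graded pieces $\mathrm{gr}_\lambda$.

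For a non-decreasing 1-Lipschitz function $\chi$, put
$$h^\chi=\bigoplus t^{\chi(\lambda_i)}\mathbf Rv_i=\sum_bt^{\chi(b)}(h\cap t^{-b}h').$$
The functions $\chi(b)=ub$, $0\le u\le1$, give the *segment* from $h$ to $h'$. To *enlarge $h$ along* $F\subset\bar h$ by a small $u>0$ means to pass to $h+t^{-u}\tilde F$, where $\tilde F$ lifts $F$.

Write $P_m=\lambda_1+\dots+\lambda_m$. For a smooth concave function $\Psi$, write $\Psi(h,h')=\sum\Psi(\lambda_i)$.

**Lemma 2.1.**

1. *A linear map sending $h$ into $g$ and $h'$ into $g'$ sends $h^\chi$ into $g^\chi$.*
2. *For segments $h_u,h'_u$, we have $\Psi(h_u,h_u')\ge\sum\Psi\big((1-u)\lambda_i(h_0,h'_0)+u\lambda_i(h_1,h'_1)\big)$.*
3. *$\Psi(h\cap g,h'\cap g')+\Psi(h+g,h'+g')\ge\Psi(h,h')+\Psi(g,g')$.*
4. *$P_m(h_0,h_n)\ge\sum P_m(h_{k-1},h_k)$. Equality holds if $\lambda_m<\lambda_{m+1}$ for each consecutive pair, and the two subspaces which these gaps define in each intermediate $\bar h_k$ are complementary.*
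5. *Enlarging $h$ along $F$ and $h'$ along $F'$ changes the sum of the exponents near $\lambda$ by $u(\dim\mathrm{gr}_\lambda F-\dim\mathrm{gr}_\lambda F')$. The changes caused by the steps of a flag add up.*

*Proof.* The second formula for $h^\chi$ gives (1).

The number $P_m$ is the largest $b$ with $\wedge^mh'\subset t^b\wedge^mh$. This gives the inequality in (4). By (1) it also shows that $P_m$ is concave along segments, and (2) follows by majorization.

At a gap, the map $t^{-P_m}\wedge^mh'\to\wedge^mh$ has reduction of rank one. The hypothesis in (4) says that these reductions have non-zero composite, which gives equality. Under small enlargements, $P_m$ changes according to the weights of the image and coimage of this reduction, which gives (5).

On a bounded interval, $\Psi$ is an affine function plus a positive integral of functions $\min(\cdot,b)$. So (3) follows from
$$\sum\min(\lambda_i,b)=\ell(h)-\ell(h'+t^bh)\tag{2.1}$$
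and the identity $\ell(h\cap g)+\ell(h+g)=\ell(h)+\ell(g)$. ∎

**Lemma 2.2.** *Consider finitely many lattices, some of them fixed, subject to finitely many conditions $f(h_i)\subset h_j$ with $f$ linear. The possible lists of exponents of all pairs form a finite union of closed polyhedra.*

*Proof.* Choose bases $g_i$. The conditions say that the entries of $g_j^{-1}fg_i$ have valuation $\ge0$. The exponents are the valuations of the diagonal matrix $d$ in an equation $g_i^{-1}g_j=udu'$, where $u^{\pm1}$ and $u'^{\pm1}$ are integral.

Take all these entries as coordinates on an affine variety, and stratify it according to which coordinates vanish. The valuations of the $\mathbf K$-points of a stratum form a finite union of closed polyhedra [MS, Theorems 3.2.3 and 3.3.5]. Imposing weak inequalities and projecting preserves this property. ∎

For a quiver representation, a lattice means a family of lattices preserved by the arrows. Dimension and volume are then vectors indexed by the vertices. The operations above preserve such lattices, provided that $F$ is a subrepresentation.

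### 2.2 Linear models

A finite set $\mathcal T$ of objects is a *semibrick* if they have no negative Ext's and $\mathrm{Hom}(T,T')=\mathbf k^{\delta_{TT'}}$. Let $\langle\mathcal T\rangle$ be its extension closure.

The minimal $A_\infty$-model of $\mathcal T$ is non-negatively graded, with only identities in degree zero. So a deformation over $\mathbf R$ or $\mathbf R/t^b$ of an object of $\langle\mathcal T\rangle$ is a twisted complex $(\bigoplus h_T\otimes T,\varphi)$. Here $\varphi$ is a representation of the $\mathrm{Ext}^1$-quiver on free modules $h_T$, with nilpotent reduction, satisfying the Maurer–Cartan relations. Morphisms of degree zero are maps of representations, and there are none of negative degree. We call this the *linear model*.

Suppose $\mathcal T\subset\langle\mathcal T'\rangle$. Write each $T$ as a twisted complex over $\mathcal T'$ with multiplicity space $\underline T$. Then the $\mathcal T'$-linear model lives on $\bigoplus h_T\otimes\underline T$, and its arrows are fixed non-commutative power series in $\varphi$.

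### 2.3 Approximate isomorphisms

**Lemma 2.3.** *In a complete curved $A_\infty$-category over $\mathbf R$, let $Y$ be a flat twisted complex and let $Y'$ be flat modulo $t^b$. Suppose there are maps $f:Y\to Y'$ and $g:Y'\to Y$ which, modulo $t^b$, are closed and have both composites homotopic to $t^c$. If $b\ge8c>0$, then $Y'$ can be changed by a multiple of $t^{b/2}$ into a flat object isomorphic to $Y$ over $\mathbf K$.*

*Proof.* We solve for the Maurer–Cartan element of $Y'$ and for $f$ together. The linearized equation is governed by the cone of $\circ f:\mathrm{End}(Y')\to\mathrm{Hom}(Y,Y')$. Its cohomology modulo $t^{b/2}$ is killed by $t^{2c}$.

Suppose the error is $t^e\eta$ with $e\ge b$. By the Bianchi identity $\eta$ is closed, so $t^{2c}\eta$ is exact modulo $t^{b/2}$. A correction divisible by $t^{e-2c}$ therefore raises $e$ by at least $b/4$. The iteration converges.

On the cone of the resulting $f$, the endomorphism $t^{2c}$ times an automorphism is exact. Hence this cone vanishes over $\mathbf K$. ∎

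## 3. Spectral networks

After fixing conventions, we describe networks in local coordinates and prove the finiteness lemma. We then apply it to limits of networks.

### 3.1 Conventions

The surface $S$ is a compact subsurface of a Riemann surface with a nowhere vanishing holomorphic quadratic differential $\nu$. Corners of angle in $(0,2\pi)$ are allowed at points of $M\subset\partial S$. Condition (C) is imposed on each smooth boundary arc.

A family is a holomorphic map from a neighborhood of $S$ to $\mathrm{Stab}(\mathcal E)$. The support property refers to a class map $K_0(\mathcal E)\to\Gamma$, and holds uniformly by compactness.

Edges of networks are curved, so in the direct limit defining $\mathcal F(S,M;\mathcal E)$ we use graphs with real-analytic edges, which may be tangent at a vertex. The category $\mathcal F_G$ of a graph only depends on cyclic orders, gradings and areas. We use the following facts from [HKS].

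* Maurer–Cartan elements can be transported along equivalences of reductions (Lemma 2.23).
* Without disk corrections, $\mathcal F_G$ is the category of global sections of a sheaf on $G$ (Proposition 3.9). At interior vertices of valency two and three, the stalks are the categories of isomorphisms and of exact triangles.
* Expanding a vertex into an edge, with areas unchanged, is a quasi-equivalence over $\mathbf R$ (Proposition 3.13). Old edges keep their labels. The new edge carries the twisted complex formed by the half-edges which it splits off.
* Over $\mathbf K$, a skeleton supports all objects (Proposition 3.17).

The classes of the labels of an object form a cycle in $H_1(S,M;\Gamma)$, with coefficients twisted by the sign of $\sqrt\nu$. This is the class map in Conjecture 1.1.

The *total phases* of an object are the sums of the grading of an edge at $z$ and the phase of a $\sigma_z$-Harder–Narasimhan factor of its label. The following lemma is the argument of [HKS, Propositions 4.6 and 4.7].

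**Lemma 3.1.** *If all total phases of $Y$ exceed those of $Y'$, then $\mathrm{Ext}^{\le0}(Y,Y')=0$ over $\mathbf k$ and over $\mathbf K$. Consequently, if all semistable objects of a stability condition $\tau$ have network representatives of their own phase, then an object with total phases in a closed interval $I$ lies in $\mathcal P_\tau(I)$.*

*Proof.* A boundary path which turns through the angle $\pi\beta\ge0$, from grading $\alpha$ to grading $\alpha'$, has degree $\beta+\alpha-\alpha'$. So the graded pieces of the Hom complex, filtered by paths and valuation, have cohomology in positive degrees only. For the second claim, apply this to the extreme Harder–Narasimhan factors. ∎

An extension over $\mathbf K$ of networks of phase $\phi$ is represented by a network of phase $\phi$: rescale the extension class to make it integral, and take the cone.

### 3.2 Gap charts

Fix $\phi$. For an object or class $E$, define a local harmonic function $\xi_E$ by
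$$d\xi_E=\mathrm{Im}\big(e^{-i\pi\phi}Z_z(E)\sqrt\nu\big).$$

By (G), near any point there are linear coordinates $(x,y)$ in which edges of phase $\phi$ have bounded slope. Orient them by increasing $x$, and choose their gradings in a common interval of length one. Their labels then lie in a single heart $\mathcal A$.

The support property gives $\partial_y\xi_E\ge c\|E\|$ on $\mathcal A$, so $\mathcal A$ has finite length. An edge $e$ with label $E\in\mathcal A$ has phase $\phi$ precisely when
$$d\xi_E(e')=0,\qquad d\xi_F(e')\le0\quad\text{for all }F\subset E.\tag{3.1}$$
We call this a *gap chart*. It remains one, with the same heart, for nearby families and phases.

As in [HKS, §4.4], the reduction of a network at an interior vertex is an object of $\mathcal A$ with two filtrations. Their graded pieces are the labels on the left and on the right. Lower edges give subobjects on the left, and upper edges give subobjects on the right. At a marked point there is one filtered object for each sector between vertical rays, and these objects form a complex.

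The next lemma extends [HKS, Proposition 4.12]; compare the vertex category of [HKKP].

**Lemma 3.2.** *In the central fiber, the networks of phase $\phi$ on a fixed graph form an abelian category of finite length, whose short exact sequences are exact triangles.*

*Proof.* On edges, kernels and cokernels are semistable of the right phase. So it suffices to show that morphisms are strict for each filtration at a vertex $v$.

Take, say, the edges to the right of $v$, and points $z_e$ on them with a common abscissa. For a filtered object $I$, consider
$$\sum_e\big(\xi_{\mathrm{gr}_eI}(z_e)-\xi_{\mathrm{gr}_eI}(v)\big).$$
Let $I$ be the image of a morphism. By (3.1) this sum is $\ge0$ for the quotient filtration and $\le0$ for the induced one. Since $\partial_y\xi>0$, passing from the former to the latter increases the sum strictly unless they agree. So they agree.

Finite length holds because it holds on each edge. ∎

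### 3.3 Finiteness

Let $\xi_j$ be finitely many real-analytic functions with $\partial_y\xi_j>0$, and put $\xi_\gamma=\sum\gamma_j\xi_j$. A *strand* is a Lipschitz graph $y_i(x)$ with a type $j_i$.

A finite system of strands is *balanced* if $\sum\xi_{j_i}(x,y_i(x))$ is constant for every subset of strands, on every interval where that subset does not meet the other strands. The *index* of a point not on a strand is the vector counting the strands of each type below it.

A *bunch* is the set of strands through a point. For almost every $x$, a bunch of class $\beta$ has a common slope, determined by
$$d\xi_\beta(1,y')=0.\tag{3.2}$$

We will use the following *crossing principle*. Suppose $\Lambda$ is linear, $g$ is smooth, and almost everywhere $g'-y_i'$ is non-zero with the sign of $\Lambda(\beta)$, where $\beta$ is the class of the bunch containing $i$. For almost every constant $c$, the graph of $g+c$ meets the strands in finitely many points, all satisfying (3.2). At each of them $\Lambda(\text{index})$ increases by $|\Lambda(\beta)|$.

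**Lemma 3.3.**

1. *The union of a balanced system on a compact interval is a finite graph with analytic edges.*
2. *Suppose balanced systems of bounded size converge uniformly to a single smooth graph $e$ with right endpoint $q$, and the functions $\xi_j$ converge in $C^1$. Then eventually all indices $\gamma$ occurring near $q$ satisfy $d\xi_\gamma(e'(q))\ge0$, for the limit functions. At a left endpoint the opposite inequality holds.*

*Proof.* (1) We show that just to the right of any abscissa the strands form disjoint level curves. The left side is symmetric. We use induction on the number of strands, so we may assume that they cannot be split into two groups which are disjoint for all small $x>0$. In particular they start at one point, the origin.

Normalize $\xi_j(0)=0$ and use $\sum_i\xi_{j_i}$ as the new coordinate $y$. Write $\xi_\gamma=d_\gamma(x)+y\,r_\gamma(x,y)$. Balancing gives
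$$\sum_iy_i\,r_{j_i}(x,y_i)=0.\tag{3.3}$$

Let $m$ be the least order of vanishing of $d_\beta$, over the classes $\beta$ of bunches occurring arbitrarily near the origin. By (3.2), $|y_i'|\le C(x^{m-1}+|y_i|)$. If $m=\infty$, Gronwall's inequality gives $y_i=0$, and we are done.

Suppose $m<\infty$, and put $X=x^m$. Then $y_i=O(X)$ and
$$dy_i/dX=-c_\beta/r_\beta(0)+o(1),$$
where $c_\gamma$ is the coefficient of $x^m$ in $d_\gamma$. For all but finitely many $w$, the crossing principle applies near the origin to the curves $y=wX+c$, with $\Lambda(\gamma)=c_\gamma+wr_\gamma(0)$.

There are finitely many indices, so almost all of these curves have a bounded number of crossings. Hence $y_i-wX$ changes sign only finitely often, and $y_i/X$ has a limit. These limits agree because the system does not split, and they vanish by (3.3).

Now fix a small $w>0$. Take a point between two strands with $X$ small, of index $\gamma$. The curve of slope $w$ through it is below all strands at $X/2$ and above all of them at $2X$. Therefore
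$$0\le c_\gamma+wr_\gamma(0)\le w.$$
If $w$ was chosen small enough, this forces $c_\gamma=0$. The same is true of the indices below and above all strands. Each $\beta$ is a difference of indices, so this contradicts the choice of $m$.

(2) Apply the crossing principle near $q$ to curves of slope $e'+\delta$, with $\Lambda(\gamma)=d\xi_\gamma(e'(q))+\delta\,\partial_y\xi_\gamma(q)$. Eventually such a curve, ending between strands near $q$, starts below all strands. So $\Lambda(\gamma)\ge0$. There are finitely many $\gamma$, so a sufficiently small $\delta>0$ gives the claim. ∎

### 3.4 Limits

**Proposition 3.4.** *Let $\sigma$ satisfy (G) and (C). Let $Y_n$ be networks with bounded central charge, for families converging to $\sigma$ and phases converging to $\phi$. Along a subsequence, their supports converge to a finite analytic graph $G$. After adding finitely many vertices, it has the following properties.*

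1. *Let $e$ be a compact arc in an open edge of $G$. For large $n$, the edges of $Y_n$ near $e$ are nearly parallel to $e$. Their labels are $\sigma$-semistable of total phase $\phi$ along all of $e$, with stable factors independent of the point.*
2. *$G$ meets $\partial S$ only in $M$, and not tangentially.*

*Proof.* In a gap chart, split each label into its simple factors. These balance at interior vertices, so $Y_n$ is a union of uniformly Lipschitz strands. By (3.1) they form a balanced system. The bound on the central charge bounds their number and their classes. Arzelà–Ascoli and Lemma 3.3(1) give $G$. At marked points we work in each sector separately.

Only finitely many classes $\beta$ have bounded norm. Add as vertices the isolated zeros of the analytic functions $d\xi_\beta(e')$.

By Lemma 3.3(2), used on both sides of a point of $e$, the nearby labels satisfy $d\xi_\beta(e')=0$. So these edges are nearly parallel to $e$. A destabilizing subobject has its class in a finite set, so (3.1) passes to the limit for large $n$. By the choice of vertices no wall is crossed along $e$. This proves (1).

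At an unmarked vertex of $G$ the classes balance. Hence the outgoing unit tangents, weighted by $|Z|$, add up to zero. By (C), an edge tangent to $\partial S$ leaves $S$. This proves (2). ∎

## 4. Ladders

Keep $Y_n$ and $G$ as in Proposition 3.4, with $n$ large. We cut a neighborhood of $G$ into strips, describe objects there by lattices, and define the functional to be maximized.

### 4.1 Strips

Around each vertex of $G$ choose a small box in a gap chart, which $G$ leaves through the vertical sides. At a marked point, cut the box along the vertical rays.

Between any two neighboring edges which leave through the same side, slit the box from that side up to a point, called a *fork*. Give the forks distinct abscissas, and cut along the vertical segments through them. The resulting pieces are the *wide strips*.

Enclose the rest of each edge in a *narrow strip*, whose ends lie on the sides of boxes. A point where an edge passes from a wide to a narrow strip is a *transition*. Marked points, forks and transitions are called *joints*.

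Each end of a strip contains one joint, and consists of two vertical rays issuing from it. Join the two joints by a *core* curve in $S$, transverse to the vertical direction. Choose coordinates with $x\in[0,1]$ analytic, $\omega=dx\wedge dy$, and core $y=0$.

Let every face of $G$ have area greater than $2a$, and put $\epsilon=a/100$. Make the total area of the strips less than $\epsilon/2$.

Each strip has a semibrick. On a wide strip it consists of the simple factors in $\mathcal A$ of the labels of $Y_n$. On a narrow strip it consists of their stable factors along $G$. Passing to a subsequence, we fix the classes and multiplicities. Let $\xi$ be the vector of the functions $\xi_T$. All its components increase with $y$.

On a sufficiently narrow strip, it is enough to test (3.1) on subobjects in $\langle\mathcal T\rangle$, for nearby families and objects of bounded length. Indeed, a maximal destabilizing subobject has bounded class and nearly the same phase along $G$. It therefore has exactly the same phase there.

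### 4.2 Objects as ladders

*Linear data* consist of:

* on each strip, a $\mathbf K$-representation $V$ of the $\mathrm{Ext}^1$-quiver of its semibrick;
* at each fork and marked point, a linear map $f$ across each shared ray, directed counterclockwise;
* at each transition, an identification $V^{\rm wide}=\bigoplus V_T^{\rm narrow}\otimes\underline T$.

A ray which is not shared has the zero space on its other side.

A *ladder* $h$ consists of subdivisions $x_0<x_1<\cdots$ of the strips into *slabs*, lattices $h(x_k)\subset V$, and edges. The maps $f$ must preserve the lattices, and the lattices must correspond at transitions. For each exponent $\lambda$ of $(h(x_{k-1}),h(x_k))$ there is one edge. It is a smooth graph $y_\lambda$ over the slab, with label $\mathrm{gr}_\lambda$, such that
$$\int y_\lambda\,dx=-\lambda,\qquad y_\lambda\le y_{\lambda'}\ \text{ for }\lambda>\lambda'.$$
Integrating only up to $x$ defines intermediate lattices $h(x)$. Up to a scalar they have the form $h^\chi$, so slabs can be subdivided.

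Consider a subdivision point, and a point $q$ on its vertical line which is not an endpoint of an edge. Let $L_q$ be the subobject of the reduction formed by the edges arriving from the left below $q$. Let $L'_q$ be the quotient formed by the edges leaving to the right below $q$. We call $L_q\to L_q'$ a *crossing map*.

On a downward ray at a joint, define the crossing map in the same way, using $f$. Upward rays are always treated by rotating the picture through $\pi$. The ladder is *closed* if all crossing maps are isomorphisms.

**Proposition 4.1.** *The object $Y_n$ determines linear data and a closed ladder $h^0$ with the same edges and labels.*

*Let $h$ be another closed ladder in these data. Suppose its edges are analytic, lie in the strips and in $\mathrm{int}\,S\cup M$, and avoid the forks. Suppose also that all exponents of $(h^0(x),h(x))$ lie in $[-2\epsilon,2\epsilon]$. Then some object with the edges and labels of $h$ is isomorphic to $Y_n$ over $\mathbf K$.*

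*Proof.* Enlarge the support of $Y_n$ to a graph $H$ by adding the cores. Through every vertex, also add a vertical segment joining all the edges of the strip at that abscissa.

Contract the vertical edges onto the cores. In the resulting graph $N$, each slab has become a *bead*, a set of parallel edges between two vertices. The expansion functor $\mathcal F_N\to\mathcal F_H$ is a quasi-equivalence, so $Y_n$ comes from $N$.

A disk on $N$ is either a bigon in a bead or has area greater than $a$. We work modulo $t^a$, so only the bigons count.

Let $e_i$ be below $e_j$ in a bead, with area $\lambda_i-\lambda_j$ between them. There is a boundary path of degree zero from $e_i$ to $e_j$ at the left end, and one back at the right end. Their product is $t^{\lambda_i-\lambda_j}$. So these paths span the ring of matrices preserving both $\bigoplus\mathbf R$ and $\bigoplus t^{\lambda_i}\mathbf R$.

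The part of the Maurer–Cartan element inside a bead is therefore one twisted complex, integral for two lattices. The other paths at a vertex, and the curvature, are those of the core, applied to the lattices at that vertex.

Now pass to linear models. The data at a vertex become an isomorphism at a subdivision point or transition, a short exact sequence at a fork, and a complex at a marked point. Since negative Ext's vanish, there are no higher homotopies, and morphisms are just compatible linear maps.

Lift these data to $\mathbf R$, and use the isomorphisms to identify the spaces along each strip. This gives $V$ and $h^0$. The relations hold modulo $t^{a-\epsilon}$ on every $h^0(x)$. These are the Maurer–Cartan relations, the compatibility of arrows at joints, and the vanishing of consecutive composites $f\circ f$.

Under expansion, a vertical edge through $q$ receives the cone of the crossing map at $q$. These edges carry zero in $Y_n$, so $h^0$ is closed.

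The ladder does not change, up to isomorphism, when $H$ is enlarged. Indeed, all expansion functors are the identity on the core. Over $\mathbf K$ each edge of a bead is isomorphic to the core by a boundary path, so these functors are determined up to rescaling such paths by units.

We may therefore assume that $H$ also contains the edges of $h$. On $h$ the relations hold modulo $t^{a/2}$. Since $h$ is closed and avoids the forks, the sequences at the forks are exact. Reading the description above backwards, $h$ defines an object on $N$ which is flat modulo $t^{a/2}$.

Multiplication by $t^{2\epsilon}$ gives maps in both directions between this object and $Y_n$. Apply Lemma 2.3 with $c=4\epsilon$, and expand. The vertical edges receive zero objects because $h$ is closed, so they can be removed. ∎

### 4.3 The functional

Extend $\xi$ from each strip to $[0,1]\times\mathbb R$, with bounded first and second derivatives and $\partial_y\xi\ge c>0$. For now we allow edges at any height. With $p_0,p_1$ the joints of a strip and $E_e$ the label of an edge $e$, put
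$$\Theta(h)=\sum_{\rm strips}\Big(\xi(p_1)\cdot\ell(h(1))-\xi(p_0)\cdot\ell(h(0))+\sum_e\iint_{y_e(x)}^0\xi_{E_e}\,dy\,dx\Big).$$
For a dimension vector $\mathbf d$ on each strip, put
$$\theta(\mathbf d)=\sum_{\rm strips}(\xi(p_1)-\xi(p_0))\cdot\mathbf d.$$
For the dimension vector of an object, this is $\mathrm{Im}(e^{-i\pi\phi}Z)$.

Let $p$ be a subdivision point or a joint. A *local subobject* $F$ at $p$ is a subrepresentation of the reduction there. At a joint it consists of one for each adjacent strip, preserved by the maps $f$ and corresponding at a transition. With $z_e$ the endpoints of the adjacent edges, put
$$\vartheta_p(F)=\sum_{e\text{ leaving}}(\xi(z_e)-\xi(p))\cdot\dim\mathrm{gr}_eF-\sum_{e\text{ arriving}}(\xi(z_e)-\xi(p))\cdot\dim\mathrm{gr}_eF.$$

Enlarge the lattices at $p$ along $F$, and restore the areas by small bumps in the edges near the points $z_e$. By Lemma 2.1(5), $\vartheta_p(F)$ is the first variation of $\Theta$, in the limit of narrow bumps. If the bumps are placed elsewhere on the edges, the points $z_e$ move accordingly.

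**Lemma 4.2.** *For a closed ladder, $\vartheta_p(F)\le0$, with equality only if the crossing maps of $F$ are isomorphisms.*

*Conversely, consider a ladder within $t^{\pm2\epsilon}$ of $h^0$. Suppose $\vartheta_p\le0$ on all local subobjects, with equality on the whole reduction. At transitions, suppose also that the filtration defined by the edges of the wide strip consists of local subobjects. Then the ladder is closed.*

*Proof.* We can write $\vartheta_p(F)$ as a sum over rays. A downward ray contributes
$$-\int\partial_y\xi\cdot\big(\dim L'_q(F)-\dim L_q(F)\big)\,dy,$$
where $F$ has the induced filtrations. In a closed ladder $L_q(F)\to L_q'(F)$ is injective. This proves the first claim.

For the converse, let $A$ be the kernel of a crossing map at $q$. Then $(A,fA)$ is a local subobject. Its left edges are below $q$ and its right edges are above $q$. If $A\ne0$, this gives
$$\vartheta_p(A,fA)>(\xi(p)-\xi(q))\cdot(\dim A-\dim fA)\ge0,$$
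a contradiction.

Dually, a non-zero cokernel, together with the image in it of the left reduction, is a local quotient with $\vartheta_p<0$. Its kernel has $\vartheta_p>0$, again a contradiction. ∎

## 5. Deformation of spectral networks

This section proves the closedness and openness statements needed for Theorem 1.3.

Let $\sigma^s$ be a path as in that theorem, let $s_n\to s_*$, and let $X$ be an object with $Z^{s_*}(X)\ne0$. Choose a continuous phase $\phi(s)$ for $Z^s(X)$, and put $\theta^s=\mathrm{Im}(e^{-i\pi\phi(s)}Z^s)$. An *$s$-network* is a network for $\sigma^s$ of phase $\phi(s)$.

**Proposition 5.1.**

(A) *If $X$ is represented by an $s_n$-network $Y_n$ for every $n$, then it is represented by an $s_*$-network.*

(B) *Suppose $X$ is represented by an $s_*$-network $Y$, and $\theta^{s_n}(F)\le0$ for all $n$ and all subnetworks $F\subset\bar Y$. Then $X$ is represented by an $s_n$-network for infinitely many $n$.*

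*Proof.* In case (B) put $Y_n=Y$. Apply Section 4 to obtain $h^0$. Define $\xi$, $\Theta$ and $\theta$ using the *target* parameter, which is $s_*$ in (A) and $s_n$ in (B). Then $\theta(\dim V)=0$, so $\Theta$ is unchanged by rescaling all lattices.

**Step 1: Discretization.** Refine the slabs of $h^0$ to width at most $\Delta$. A *staircase* is a ladder on this subdivision with horizontal edges. It is determined by its lattices. Below, $o(1)$ refers to letting first $\Delta\to0$ and then $n\to\infty$.

On staircases, a slab of width $\Delta_k$ contributes to $\Theta$ a term $\Psi(h(x_{k-1}),h(x_k))$ for each type, with $\Psi''\le-c/\Delta_k$. So $\Theta$ is concave along segments.

Let $\mathcal B$ be the set of staircases with $t^\epsilon h^0\subset h\subset h^0$ at all subdivision points. By Lemma 2.2, their exponents and volumes form a compact set. Choose a maximizer $h\in\mathcal B$ of $\Theta$, and among the maximizers one of largest total volume.

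**Step 2: The maximizer is near $G$.** Regard $h^0$ as a staircase by flattening its edges. The first variation at $p$ along $F$ is then $\vartheta_p(F)$, computed on the original closed ladder, plus the integrals of $d\xi_{\mathrm{gr}_eF}$ over the adjacent half-edges. The error is quadratic in the adjacent widths.

The first term is $\le0$ by Lemma 4.2. The integrands are $\le o(1)$ by (3.1), since $Y_n$ is a network for a parameter close to the target.

A segment starting at $h^0$ begins, up to rescaling, with enlargements along the flags $\mathrm{Fil}_b$. For an endpoint in $\mathcal B$, only $0\le b\le\epsilon$ occur. So the initial derivative of $\Theta$ is $\le o(1)$, and concavity gives $\Theta\le\Theta(h^0)+o(1)$ on $\mathcal B$.

Apply this to midpoints and use Lemma 2.1(2). We obtain
$$\Theta(g)\le\Theta(h^0)+o(1)-c\,\|y^g-y^{h^0}\|^2_{L^2}\qquad(g\in\mathcal B),\tag{5.1}$$
where $y^g$ lists the heights of the strands of each type in order. In particular the strands of $h$ are $L^2$-close to those of $h^0$.

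**Step 3: The constraint is inactive.** Let $\mu_i(x_k)\in[0,\epsilon]$ be the exponents of $(h^0(x_k),h(x_k))$. We claim that they are all at most $\epsilon/2$, for large $n$ and small $\Delta$.

For $0\le b\le\epsilon$, both $h\cap t^bh^0$ and $h+t^bh^0$ lie in $\mathcal B$. By Lemma 2.1(3) and (5.1), both are maximizers up to $o(1)$. So their strands are also $L^2$-close to those of $h^0$.

The change of volume along a strip is the integral of the heights. By (2.1), the sum $\sum_i\min(\mu_i,b)$ therefore varies by $o(1)$ along each strip, uniformly in $b$. Hence each $\mu_i$ varies by $o(1)$.

Consequently $(0,\epsilon/2)$ contains an interval $J$, of length bounded below, which contains no exponent on any strip. Let $\mathbf d$ count the exponents below $J$. It is constant along each strip.

Suppose the claim fails. Lower all exponents above $J$ by a small $u$. This is an operation $h\mapsto h^\chi$, so it stays in $\mathcal B$, and it increases the volume. By Lemma 2.1(1),
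$$h^\chi(x_k)+t^bh^\chi(x_{k-1})\subset\big(h(x_k)+t^bh(x_{k-1})\big)^\chi,$$
where the right side is formed relative to the same sum for $h^0$.

Consecutive lattices have exponents $O(\sqrt\Delta)$ by (5.1). So the lattice in parentheses has the same number of exponents above $J$, and its volume increases by the same amount. By (2.1), no slab term of $\Theta$ decreases. Thus
$$\Theta(h^\chi)\ge\Theta(h)-u\,\theta(\mathbf d).$$
The choice of $h$ forces $\theta(\mathbf d)>0$.

Now return to the unflattened ladder $h^0$, and let $b$ be the midpoint of $J$. For every $x$, let $F(x)\subset\overline{h^0(x)}$ be $\mathrm{Fil}_b$ with respect to $h(x_k)$, where $x_k$ is an end of the slab containing $x$. Because of the gap $J$, either end gives the same result.

On a slab, $F(x)$ is the reduction of a fixed $\mathbf K$-subspace. So after a finite subdivision it is given by subobjects $F_e$ of the labels. Telescoping gives, for any parameter $s$ near $s_*$,
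$$\theta^s(\mathbf d)=\sum_p\vartheta^s_p(F)+\sum_e\int_ed\xi^s_{F_e}.\tag{5.2}$$
For the parameter at which $Y_n$ is a network, every term on the right is $\le0$.

There are only finitely many possibilities for $\mathbf d$. In case (A) we have $\theta^{s_n}(\mathbf d)\le0<\theta^{s_*}(\mathbf d)$, which is impossible for large $n$.

In case (B) we have $\theta^{s_*}(\mathbf d)\le0<\theta^{s_n}(\mathbf d)$, so $\theta^{s_*}(\mathbf d)=0$ for large $n$. Then all terms of (5.2) vanish at $s_*$. The $F_e$ satisfy (3.1), and by Lemma 4.2 the crossing maps of $F$ are isomorphisms. So $F$ is a subnetwork of $\bar Y$ with $\theta^{s_n}(F)>0$, contrary to the hypothesis.

This proves the claim. The staircase $t^{\epsilon/4}h$ is then an interior maximizer. By concavity, $h$ maximizes $\Theta$ among *all* staircases.

**Step 4: The limit $\Delta\to0$.** Fix a large $n$. At an interior subdivision point, let $L_y$ be the subobject formed by the arriving edges below height $y$. Let $U_y$ be the subobject formed by the leaving edges above height $y$. The first variation is $\le0$ on all subrepresentations, and zero on the whole reduction.

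Let $\delta$ be the sum of the two adjacent widths. Since $\partial_y\xi\ge c$ and $\partial_x\xi$ is bounded, there is a constant $C$ with
$$L_y\cap U_{y+C\delta}=0,\qquad L_y+U_{y-C\delta}=\overline{h(x_k)}.$$
Otherwise this intersection, or this sum, would have positive first variation. So the ordered heights of each type change by at most $C\delta$.

If no edge is within $C\delta$ of height $y$, the reduction is $L_y\oplus U_y$. Then the first variation vanishes on both summands. This is the discrete form of balancing.

A subsequence of the strands thus converges uniformly to a balanced system, with Lipschitz constant independent of $n$. By (5.1), this system is uniformly close to $G$. So it lies in the strips, where $\xi$ is analytic, and avoids the forks. By Lemma 3.3(1), it is a finite graph $\Sigma$. Cut the strips into slabs at the vertices of $\Sigma$.

On such a slab, the exponents of the staircase lattices at the two ends converge to the numbers $-\int y_e\,dx$, for $e$ an edge of $\Sigma$, with the correct multiplicities. To see this, work on a compact subinterval of the interior of the slab, and apply Lemma 2.1(4). It computes $P_m$ whenever $m$ separates two edges of $\Sigma$. In between, it gives a lower bound for $P_m$, and convexity of $P_m$ in $m$ gives the matching upper bound in the limit. The omitted ends contribute arbitrarily little.

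By Lemma 2.2, the limiting exponents, including those relative to $h^0$, are attained by actual lattices. We obtain a ladder $h^*$ with edges $\Sigma$, within $t^{\pm2\epsilon}$ of $h^0$. The value $\Theta(h^*)$ is the limit of the staircase maxima.

Any ladder can be sampled at the subdivision points to give staircases whose values converge to its own. Hence $h^*$ maximizes $\Theta$ among all ladders.

**Step 5: The maximizer is a network.** By maximality, $\vartheta_p\le0$ on all local subobjects, with equality on the whole reduction.

Consider a transition on an edge $e$ of $G$, with the wide strip on the left. By Lemma 3.3(2), $d\xi^{s_*}_{L_q}(e')\ge0$. The reduction at the transition lies in $\langle\mathcal T\rangle$ for the narrow strip, so it is semistable along $e$. Thus $L_q$ is semistable of the same phase, and lies in $\langle\mathcal T\rangle$. Lemma 4.2 now shows that $h^*$ is closed.

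Inside a slab the reduction is the direct sum of the labels. So any subobject $F$ of a label is a local subobject. Placing the bumps at points $z$ before $z'$ on that edge gives $\xi_F(z')\le\xi_F(z)$. Together with balancing, this is (3.1).

It remains to check that $\Sigma$ stays in $S$ near a marked point. By Proposition 3.4(2), there is a generic line from that point between $G$ and the boundary arc. We choose the box so small that the crossing principle applies to its parallels on the outer side.

These parallels start on an unshared ray, on which no edge ends because $h^*$ is closed. They end beyond all strands. So they have the same index at both ends, and cross no strand.

Proposition 4.1 now gives the required network. ∎

## 6. Proof of the main theorems

We first show how to arrange the hypothesis of Proposition 5.1(B). We then carry out the continuity method, and finally deform a family on the disk to a trivial one.

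### 6.1 Choice of representative

**Lemma 6.1.** *Let $X$ be represented by a network of phase $\phi$. Let $\theta$ be a real linear function of classes with $\theta(X)=0$. Suppose $\theta(F)\le0$ for every exact triangle $F\to X\to Q$ of networks of phase $\phi$. Then $X$ has a network representative $Y$ on the same graph, such that $\theta\le0$ on all subnetworks of $\bar Y$.*

*Proof.* By Lemma 3.2, the simple factors of the reduction form a semibrick in the central fiber. Their $\mathrm{Ext}^1$ groups are finite-dimensional, since long boundary paths only contribute in high degrees.

Pass to a minimal model over $\mathbf R$, as in [HKS, §4.4]. The representative becomes a lattice in a representation $V$ of the $\mathrm{Ext}^1$-quiver. Every lattice in $V$ gives a network representative of $X$, and the subnetworks of its reduction are the subrepresentations.

Subrepresentations of $V$ give triangles of networks, so $V$ is $\theta$-semistable. Replace $\theta$ by a rational vector with the same signs on the finitely many dimension vectors $\le\dim V$.

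By King's theorem [K], some semi-invariant of weight a positive multiple of $\theta$, with coefficients in $\mathbf k$, does not vanish on $V$. Its value in a basis of any lattice is integral. So $\theta\cdot\ell(h)$ is bounded above, and by Lemma 2.2 it attains its maximum. Enlarging a maximizer along a subrepresentation $F\subset\bar h$ shows that $\theta(F)\le0$. ∎

### 6.2 Deformation invariance

*Proof of Theorem 1.3.* Suppose the conjecture holds at $s_0$, with stability condition $\tau^{s_0}$. We prove it on $[s_0,s_0+\delta]$, with $\delta$ independent of $s_0$.

Integrating the uniform support property along a network gives
$$|Z^s(X)-Z^{s_0}(X)|\le C|s-s_0|\,|Z^{s_0}(X)|$$
for all semistable $X$. By Bridgeland's deformation theorem ([B1, Theorem 7.1], [B2, Lemma 4.5]), there is a uniform $\delta$ for which $Z^s$ lifts to a path $\tau^s$ of stability conditions. We may assume that the slicings of $\tau^s$ and $\sigma^s_z$ stay within $1/100$ of those at $s_0$.

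Masses for $\tau^s$ and $\tau^{s_0}$ are comparable. So there are constants with $|Z^s(X)|\ge c>0$ and $|\partial_sZ^s(X)|\le C'|Z^s(X)|$ for all non-zero $\tau^s$-semistable $X$.

Let $X$ be $\tau^{s_1}$-semistable, with $s_1\in[s_0,s_0+\delta]$. We find a network representative by induction on the integer part of $e^{C'(s_1-s_0)}|Z^{s_1}(X)|/c$.

Let $[s',s_1]\subset[s_0,s_1]$ be the largest interval on which $X$ is semistable. Stability is an open condition, so either $s'=s_0$, or $X$ is strictly semistable at $s'$. In the second case the induction hypothesis applies to its stable factors. In both cases $X$ is represented by an $s'$-network.

By Proposition 5.1(A), there is a largest $s_*\in[s',s_1]$ for which $X$ is represented by an $s_*$-network. Suppose $s_*<s_1$, and let $s_n\searrow s_*$.

Let $F\to X\to Q$ be a triangle of $s_*$-networks. Lemma 3.1, applied at $s_0$, shows that the $\tau^{s_n}$-phases of $F$ and $Q$ are within $1/10$ of $\phi(s_n)$. So the triangle is a short exact sequence in the heart centered at $\phi(s_n)$. Semistability of $X$ gives $\theta^{s_n}(F)\le0$.

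Pass to a subsequence along which the finitely many signs used in Lemma 6.1 are constant. That lemma then gives one representative satisfying the hypothesis of Proposition 5.1(B). This contradicts the maximality of $s_*$, so $s_*=s_1$.

Thus all $\tau^{s_1}$-semistable objects have network representatives. The converse follows from Lemma 3.1. ∎

### 6.3 The disk

*Proof of Theorem 1.2.* Approximating the Riemann map, choose a holomorphic coordinate $z$ near $S$ in which $S$ is strictly convex and contains $0$. Using the action of $\mathbb C$ on $\mathrm{Stab}(\mathcal E)$, we may take $\nu=dz^2$.

The families $\sigma_{sz}$ connect $\sigma$ to the constant family $\sigma_0$. By (G), after a rotation, $\sigma_0$ has a finite-length heart $\mathcal A$ with $\mathrm{Re}\,Z\ge c\|\cdot\|$ on $\mathcal A$. Scale $\mathrm{Im}\,Z$ to zero. Condition (G) holds along the whole path, on a neighborhood of $S$.

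Condition (C) may fail along this path, so we enlarge the surface. Choose a finite set $M^+\subset\partial S$ containing $M$. Join its consecutive points by circular arcs of a fixed large curvature, bulging outwards. If $M^+$ is dense enough, they bound a slightly larger disk $S^+\supset S$.

By the support property, $|d\log|Z_z(E)||$ is bounded over all semistable $E$ along the path. So $S^+$ satisfies (C) for every family on the path.

*The final family.* Here all objects of $\mathcal A$ have phase zero. Choose a direction not parallel to any chord of $M^+$ as the vertical. Join the marked points in order of abscissa. This is a skeleton without disk corrections.

The objects $T\otimes e$, with $T$ simple in $\mathcal A$ and $e$ an edge, have a non-negatively graded minimal model with only identities in degree zero. In a twisted complex, the components along identities make the multiplicity modules into a complex. Its truncations are twisted subcomplexes.

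Over $\mathbf K$ this gives a bounded t-structure. Its heart has finite length, and consists of representations of the type $A$ quiver of the skeleton in linear models over $\mathbf K$. The central charge lies in a half-plane on it, and defines a stability condition with the support property.

Forget the arrows coming from $\mathcal A$. A representation is then a sum of interval modules. These correspond to the chords, and are stable because $M^+$ is in strictly convex position. The filtration by slope is canonical, so the forgotten arrows preserve it.

The factors of this filtration are sums of parallel chords, labelled by deformations of objects of $\mathcal A$ (use [HKS, Proposition 5.1]). So every semistable object has a network representative. By Lemma 3.1 the conjecture holds for the final family.

By Theorem 1.3, it holds for $\sigma$ on $(S^+,M^+)$.

*Removing the extra marked points.* The curves parallel to $\partial S$ and close to it satisfy (C). As in Proposition 3.4(2), a network cannot touch such a curve from inside at an unmarked point. So all networks for $\sigma$ lie in $S$ and meet $\partial S$ only in $M^+$. There their edges point strictly inwards.

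Let $p\in M^+\setminus M$. Expanding a leg at $p$ and taking the object on it defines an exact restriction functor $Y\mapsto Y_p$, with values in deformations of objects of $\mathcal E$. Normalize gradings by the inward normal. For a network of phase $\phi$, the reduction of $Y_p$ lies in $\mathcal P_p(\phi-\frac12,\phi+\frac12)$. It follows that $Y_p$ vanishes over $\mathbf K$ only if no edge of $Y$ ends at $p$.

Let $X$ belong to the full subcategory $\mathcal F(S,M;\mathcal E)_{\mathbf K}$, so that $X_p=0$. Let $F\to X\to Q$ be the decomposition into phases $>\phi$ and $\le\phi$. Then $F_p[1]\cong Q_p$ over $\mathbf K$.

The left side has a reduction with phases $>\phi+\frac12$, and the right side has one with phases $<\phi+\frac12$. So there is no non-zero map from the left side to the right side, and both vanish.

Hence no Harder–Narasimhan factor of $X$ has an edge ending in $M^+\setminus M$. The stability condition therefore restricts to $\mathcal F(S,M;\mathcal E)_{\mathbf K}$, and its semistable objects are exactly those represented by networks in $(S,M)$. ∎

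### 6.4 Further questions

The results above do not settle Conjecture 1.1 in full. Condition (G) provides the finite-dimensional linear models at vertices on which the proof depends.

**Problem 6.2.** Remove (G), for instance when $\mathcal E$ is the derived category of an elliptic curve.

On surfaces other than the disk, Theorem 1.3 reduces the conjecture to one family in each deformation class satisfying (G) and (C).

**Problem 6.3.** Verify the conjecture for one family in each such class, and extend Proposition 5.1 to schobers with singular fibers.
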